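# Noisy Computing of General Circuits with Sublogarithmic Overhead

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a Boolean function of $n$ variables that has a circuit with $s\ge n$ gates. We study how many gates are needed to compute $f$ when every gate errs independently with a small constant probability $p$. Von Neumann's method uses $O(s\log s)$ gates, and this has remained the best bound for general circuits. We show that
$$O\big(s(\log s)^{1/4+\epsilon}+n\log n\big)$$
gates suffice, for every fixed $\epsilon>0$ and without any assumption on the depth, width or wiring of the circuit. The second term is necessary by known lower bounds. In particular, a logarithmic overhead can be necessary only for functions that have circuits of linear size. The main tool is a network that carries out many unrelated permutations at once and protects each output bit against $t-1$ faults, at a cost of $O(t^{1/4+\epsilon})$ per bit. Repetition costs $\Theta(t)$ per bit.

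## I. Introduction

Repetition makes a noisy computation reliable at the price of a logarithmic factor. A central question in noisy computing is when this price has to be paid. If only the readings of the input are noisy, sharp answers are available. Feige et al. (1994) determined the order of the query complexity of threshold functions. Wang et al. (2024) found the leading constant for thresholds $k=o(n)$, and Gu et al. (2025) found it for all $k$. In that model, the readings are processed without error.

We study the older problem of von Neumann (1956), in which the processing is noisy too. A *circuit* has gates of fan-in at most two, each computing an arbitrary Boolean function, with no restriction on fan-out. Its *size* is its number of gates. In a *noisy circuit*, the output of every gate is flipped independently with probability $p$. For $f:\{0,1\}^n\to\{0,1\}$, let $\mathsf C(f)$ be the least size of a circuit for $f$. Let $\mathsf C_p(f)$ be the least size of a noisy circuit that outputs $f(\mathbf x)$ with probability at least $2/3$ for every $\mathbf x$.

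For small constant $p$ and $s=\mathsf C(f)$, the classical upper bound is
$$\mathsf C_p(f)=O(s\log s) \tag{1}$$
(von Neumann, 1956; Dobrushin and Ortyukov, 1977b; Pippenger, 1985). This bound is often described as optimal, because parity has $\mathsf C(f)=O(n)$ and $\mathsf C_p(f)=\Omega(n\log n)$. However, the lower bound only accounts for reading the input. It leaves open whether the logarithm must be paid for every gate of a computation, or only for every input variable.

We show that the full logarithm is needed only for the input variables: for every $\epsilon>0$,
$$\mathsf C_p(f)=O\big(s(\log s)^{1/4+\epsilon}+n\log n\big).$$
To our knowledge, this is the first improvement in the order of (1) for general circuits. The table compares the two bounds. The improvement is asymptotic, and our constants are large.

| Noiseless size | Bound (1) | This paper |
|---|---|---|
| $n\sqrt{\log n}$ | $n(\log n)^{3/2}$ | $n\log n$ |
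| $n\log n$ | $n(\log n)^{2}$ | $n(\log n)^{5/4+\epsilon}$ |
| $n^2$ | $n^2\log n$ | $n^2(\log n)^{1/4+\epsilon}$ |

### A. Related Work

A function of sensitivity $\sigma$ needs $\Omega(\sigma\log\sigma)$ noisy gates. This was stated by Dobrushin and Ortyukov (1977a), proved for parity by Pippenger et al. (1991), and proved in general by Reischuk and Schmeltz (1991) and Gács and Gál (1994). Gu et al. (2026) give general lower bounds for adaptive noisy queries. None of these bounds exceeds order $n\log n$. In the other direction, Pippenger (1985) achieved constant overhead for almost all functions, by exploiting the structure of their optimal circuits of exponential size.

Computation on encoded data was developed by Spielman (1996) and Romashchenko (2006), and by Anshu et al. (2026) for adversarial faults. We use Spielman's method of computing on products of Reed–Solomon codes. The obstacle to lowering the overhead by coding is the wiring of the simulated circuit. The usual solution is a switching or sorting network, which costs at least a logarithmic factor; see also Damgård et al. (2010). The same obstacle appears for quantum circuits. Nguyen and Pattison (2024) obtain nearly logarithmic overhead, trace the logarithm to the wiring, and conjecture that it is inherent. Han and Liu (2026) remove the lower-order factors.

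Our routing network draws on several earlier ideas. Sending coded shares along disjoint paths is due to Rabin (1989). Cycles are used to protect network links by Grover and Stamatelakis (1998) and Parter and Yogev (2019). Obtaining disjoint checks from the lines of a plane is standard in majority-logic decoding. The idea that one long edge can serve every edge of a path was suggested by the graph powering of Dinur (2007).

### B. Notation

We write $[n]=\{1,\dots,n\}$ and use calligraphic letters for sets. Logarithms are natural unless a base is shown, and $\mathbb F_q$ is the field with $q$ elements. Constants in Landau notation, including those in exponents such as $t^{O(1)}$, may depend on $\epsilon$.

Let $y$ be a function on a finite set $\mathcal X$ and let $\pi$ be a permutation of $\mathcal X$. Then $y\pi$ is defined by $(y\pi)(\pi(x))=y(x)$. Products of permutations are read from left to right, so $y(\pi\pi')=(y\pi)\pi'$.

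## II. Main Results

We prove two theorems. The first bounds the size of noisy circuits, and the second is the combinatorial result behind it.

**Theorem 1 (Upper bound).** *There is an absolute constant $p_0>0$ with the following property. Fix $\epsilon>0$ and let $p\le p_0$. If $f:\{0,1\}^n\to\{0,1\}$ has a circuit of size at most $s$, where $s\ge n\ge2$, then*
$$\mathsf C_p(f)=O\big(s(\log s)^{1/4+\epsilon}+n\log n\big).$$

Section III outlines the proof, and Appendix A gives it in full.

For the second theorem, a *register* is an element of $\{0,1\}^{\mathcal X}$, where $\mathcal X$ is a finite set of *positions*. A *routing network* is a straight-line program on registers with two kinds of instructions.

- A *local instruction* applies one Boolean gate to at most two registers, position by position. It makes no errors.
- A *link* is assigned a permutation $\pi$ and is meant to turn a register $y$ into $y\pi$, but its output may be arbitrary. The pair (link, $x$) *fails* if the output differs from $y\pi$ at position $x$.

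**Theorem 2 (Routing).** *Fix $\epsilon>0$. For every integer $t\ge2$ there are an integer $k=O(t^2)$ and a routing network with $k$ inputs, $k$ outputs and $O(k\,t^{1/4+\epsilon})$ instructions such that the following holds. Given any finite set $\mathcal X$ and permutations $\pi_1,\dots,\pi_k$ of $\mathcal X$, one can assign permutations to the links, and choose sets $\mathcal K(a,x)$ of (link, position) pairs for $a\in[k]$ and $x\in\mathcal X$, so that:*

1. *$\mathcal K(a,x)$ contains $O(t^3)$ pairs, no two of which have the same link.*
2. *In every execution, on any inputs $y_1,\dots,y_k$, the $a$th output agrees with $y_a\pi_a$ at $x$ unless at least $t$ pairs in $\mathcal K(a,x)$ fail.*

We call $\mathcal K(a,x)$ a *cone*. The network is described in Section IV and analyzed in Appendix B.

**Corollary 1 (Logarithmic overhead requires linear complexity).** *Let $p\le p_0$. If a sequence of functions satisfies $\mathsf C(f)=\omega(n)$, then $\mathsf C_p(f)=o\big(\mathsf C(f)\log \mathsf C(f)\big)$.*

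Indeed, both terms in Theorem 1 are $o(s\log s)$ when $s=\omega(n)$.

**Corollary 2 (Tight bounds).** *Fix $p\in(0,p_0]$ and $\epsilon>0$. If $f$ has sensitivity $\Omega(n)$ and $\mathsf C(f)=O(n(\log n)^{3/4-\epsilon})$, then $\mathsf C_p(f)=\Theta(n\log n)$.*

The upper bound is Theorem 1, and the lower bound is the sensitivity bound quoted in Section I-A. From (1), the same conclusion follows only when $\mathsf C(f)=O(n)$.

**Remark 1 (The remaining gap).** We do not prove that the exponent $1/4$ is optimal. The known lower bounds are consistent with $\mathsf C_p(f)=O(s+n\log n)$.

## III. Main Idea in the Proof of the Upper Bound

Let $t\approx\log s/\log\log s$. We can afford any small power of $t$ as an overhead, and we use this freedom throughout.

***Modules.*** We apply von Neumann's method only to subcircuits of size $t^{O(1)}$, called modules. At overhead $O(\log^2t)$, modules fail independently with probability $t^{-\kappa}$, for a large constant $\kappa$. A given set of $t^{O(1)}$ modules then contains $t$ faulty ones with probability much less than $1/s$. It therefore suffices to tolerate fewer than $t$ faults in each of about $s$ such sets.

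***Words.*** Data are stored in words of $\Theta(t)$ bits, encoded with a product of Reed–Solomon codes. Bitwise operations and cyclic shifts of words can be made reliable at small overhead. They suffice to evaluate any shallow circuit of size $t^{O(1)}$.

***Deep circuits.*** The gates of a deep circuit cannot be evaluated in parallel, but a claimed evaluation can be checked in parallel. We evaluate a piece of the circuit unreliably, check it reliably, and try again if needed. A recursion of constant depth gives enough attempts to outlast the faults. This resembles the hierarchical rewinding of Schulman (1992).

***Wiring.*** We cut the given circuit into consecutive segments of size $t^{O(1)}$ and evaluate each as above. What remains is to carry bits between segments. Two segments may be joined by only one wire, so there is no block of bits with a common origin and destination to encode together. Repeating each such bit $t$ times would bring back the logarithm. Theorem 2 replaces this factor $t$ by $t^{1/4+\epsilon}$.

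## IV. Main Idea in the Proof of the Routing Theorem

***Detours.*** Take permutations $g_1,\dots,g_j$ and add one more, their product $g_j\cdots g_1$, which we call the *chord*. For every $i\in[j]$,
$$g_{i+1}^{-1}\cdots g_j^{-1}\,(g_j\cdots g_1)\,g_1^{-1}\cdots g_{i-1}^{-1}=g_i. \tag{2}$$
Thus one new link gives each of the $j$ permutations a detour around its own link.

***Many disjoint detours.*** Let $K\ge8$ be a power of two, let $j\le K$, and fix distinct $\alpha_1,\dots,\alpha_j\in\mathbb F_K$. Index $jK$ permutations $\pi_{i,a}$ by the *points* $(i,a)\in[j]\times\mathbb F_K$. For $(u,v)\in\mathbb F_K^2$, the *line* $(u,v)$ has slope $v$ and passes through the points $(i,u+v\alpha_i)$, $i\in[j]$. Each point lies on one line of each slope, and two of these lines have no other point in common. Giving every line a chord therefore gives every permutation $K$ disjoint detours.

A *message of length $m$* is a function $\mathcal X\to\mathbb F_K^m$, stored in $m\log_2K$ registers. Suppose $K$ divides $m$. At each position, cut the message into groups of $K/2$ symbols and encode each group by a Reed–Solomon code of length $K$. The symbols with index $v\in\mathbb F_K$ form *share* $v$, which has length $2m/K$. At each position, decoding succeeds if at most $K/4$ shares are wrong. Algorithm 1 sends each share along its own detour.

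> **Algorithm 1:** Detour gadget with parameters $K$ and $j$
>
> **Data:** Messages $y_{i,a}$ of length $m$ and permutations $\pi_{i,a}$, for $(i,a)\in[j]\times\mathbb F_K$.
>
> **Result:** Estimates of $y_{i,a}\pi_{i,a}$.
>
> 1. Encode each $y_{i,a}$. Give its share $v$ the *origin* $i$, and assign it to the line of slope $v$ through $(i,a)$.
> 2. *(First relays.)* For $i=1,\dots,j$ and each $a$: apply $\pi_{i,a}^{-1}$ to all shares of origin less than $i$ on the lines through $(i,a)$.
> 3. *(Chords.)* For each line $(u,v)$: apply $g_j\cdots g_1$ to its $j$ shares, where $g_i=\pi_{i,u+v\alpha_i}$.
> 4. *(Second relays.)* For $i=1,\dots,j$ and each $a$: apply $\pi_{i,a}^{-1}$ to all shares of origin greater than $i$ on the lines through $(i,a)$.
> 5. Decode each message from its $K$ shares.

Each relay or chord is a single *transmission*: the shares involved are concatenated into one message and permuted together. After padding with zeros, the gadget uses, per input message,
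$$2\text{ relays of length }2mj\qquad\text{and}\qquad K/j\text{ chords of length }2mj/K. \tag{3}$$
An output is wrong only if more than $K/4$ transmissions are wrong. We implement the transmissions recursively, so each level multiplies the number of faults needed for an error by $K/4$.

***Why the exponent is 1/4.*** Relays are few but long, while chords are many but short. Write $j=K^{1-\theta}$ and ignore constants. Passing to a relay multiplies the length by $K^{1-\theta}$. Passing to a chord divides the length by $K^\theta$ and multiplies the number of messages by $K^\theta$.

We let $\theta$ increase slowly from $0$ to $1$ as a function of the length. This confines all lengths to a short range. Along any branch of the recursion, the changes in length must then nearly cancel, so chords make up a fraction $1-\theta$ of the steps taken with a given $\theta$. The number of messages thus grows by $K^{\theta(1-\theta)}\le K^{1/4}$ per level, while the fault tolerance grows by about $K$. Appendix B proves this with a quadratic potential.

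## V. Conclusion and Discussion

We have reduced the overhead of computing with noisy gates from $\log s$ to $(\log s)^{1/4+\epsilon}$, apart from the unavoidable cost of reading the input. Several questions remain.

**The optimal exponent.** Every part of the construction other than routing and reading the input has overhead $(\log s)^{\epsilon}$. A smaller exponent in Theorem 2 would therefore carry over to Theorem 1. We do not know whether $t^{o(1)}$ instructions per permutation are possible.

**Depth and fan-out.** Our simulation evaluates segments one after another, so it does not preserve depth. It also uses gates whose fan-out grows with $s$. We leave open whether the same size can be achieved with small depth overhead, or with bounded fan-out of the gates.

**Quantum circuits.** Between encoding and decoding, Algorithm 1 only moves shares and never copies them. This suggests a quantum version, which would bear on the conjecture of Nguyen and Pattison (2024). We have not proved such a result.

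## Appendix A: Detailed Proof of Theorem 1

Besides Theorem 2, we use four known facts.

- **(F1)** For $p$ below an absolute constant, a function with a circuit of size $S\ge2$ has a noisy circuit of size $O(S\log S)$ with error probability at most $1/4$ on every input (Pippenger, 1985).
- **(F2)** Reed–Solomon codes of length $q$ over $\mathbb F_q$ can be encoded, and decoded from fewer errors than half the distance, by circuits of size polynomial in $q$.
- **(F3)** Every permutation of a finite set $\mathcal X\times\mathcal Y$ is a product of three permutations, where the first and third preserve the $\mathcal X$-coordinate and the second preserves the $\mathcal Y$-coordinate (see Beneš, 1965).
- **(F4)** For every $g\ge2$ there is a *universal circuit* of size $O(g\log g)$. By fixing its $O(g\log g)$ *program* inputs, it can be made to compute the function of any circuit with at most $g$ inputs, $g$ gates and $g$ outputs (Valiant, 1976).

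### A. Modules and Words

By (F1), we may assume that $s$ is large in terms of $\epsilon$. Put $t=\lceil\log s/\log\log s\rceil$. Let $d\ge2$ be an integer depending only on $\epsilon$, to be chosen later. Let $q$ be the least power of two with
$$q^d>3\cdot64^d\,t, \tag{4}$$
and define
$$h=q/4,\qquad B=h^d,\qquad E=8^dt,\qquad P=t^3.$$
Then $q=\Theta(t^{1/d})$ and $B=\Theta(t)$. We write $\tilde O(S)$ for $O(q^cS)$, where $c$ is an **absolute** constant, independent of $d$ and $\epsilon$. Every fixed power of $\log t$ is $O(q)$.

A *modular circuit* is an acyclic interconnection of circuits called *modules*, each with $t^{O(1)}$ gates. Every output of a module is one of its gates, and the size of a modular circuit is its total number of gates. A *faulty* module produces arbitrary output bits, but all readers of an output see the same bit. The other modules compute correctly. A *region* is a set of $t^{O(1)}$ modules. It is *good* if fewer than $t$ of them are faulty.

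**Lemma 1.** *There is an absolute constant $p_0>0$ such that the following holds for $p\le p_0$ and every constant $\kappa$. Consider a modular circuit whose modules that read only input variables have total size $S_0$, and whose other modules have total size $S_1$. There is a noisy circuit of size $O(S_0\log t+S_1\log^2t)$ with a bundle of $O(\log t)$ wires for each module output. The majority values of the bundles form an execution of the modular circuit in which modules are faulty independently, each with probability at most $t^{-\kappa}$.*

Fix a cyclically ordered set $\mathcal H\subset\mathbb F_q$ of size $h$. A *table* is a function $\mathbb F_q^d\to\mathbb F_q$. Let $\mathcal C$ be the linear code of tables of polynomials with degree less than $h$ in each variable. Each $w:\mathcal H^d\to\mathbb F_q$ extends to a unique codeword $\mathrm{Enc}(w)\in\mathcal C$. A table *represents* $w$ if it differs from $\mathrm{Enc}(w)$ in at most $E$ points. This determines $w$, since the distance of $\mathcal C$ is at least $(3q/4)^d>2E$. We call $w$ a *word* if all its $B$ values lie in $\{0,1\}$.

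A modular circuit *implements* a map if, whenever its input tables represent some arguments and fewer than $t$ of its modules are faulty, its output tables represent the values of the map on those arguments.

**Lemma 2.** *Each of the following instructions on functions $w,w':\mathcal H^d\to\mathbb F_q$ can be implemented in size $\tilde O(B)$:*

1. *produce a fixed word;*
2. *compute $c_0+c_1w+c_2w'+c_3ww'$ pointwise, for fixed $c_0,\dots,c_3\in\{0,1\}$;*
3. *shift $w$ cyclically along one of the $d$ axes.*

*Moreover, there are noiseless circuits of size $\tilde O(B)$ that compute $\mathrm{Enc}(w)$ from $w$, and $w$ from any table representing it.*

Since $\mathbb F_q$ has characteristic two, the second instruction includes every bitwise Boolean gate on words. The next lemma turns unprotected bits into tables that are safe to compute with, even when their content is wrong. Testing unreliably prepared codewords before use is also a step in Nguyen and Pattison (2024).

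**Lemma 3.** *There is a modular circuit of size $\tilde O(PB)$, called an importer, that reads $PB$ bits and outputs $P$ tables. If fewer than $t$ of its modules are faulty, each table represents some word. If none is faulty, these words consist of the given bits.*

A *circuit on words* is a Boolean circuit whose inputs and outputs are grouped into words. Its *volume* is its total number of inputs, gates and outputs.

**Lemma 4.** *A circuit on words of volume $S\le t^{O(1)}$ and depth $O(\log t)$ can be implemented in size $\tilde O(S)$.*

From these lemmas we derive two propositions. The first removes the restriction on depth.

**Proposition 1.** *If $t^6\le S\le t^{O(1)}$, every circuit on words of volume at most $S$ can be implemented in size $\tilde O(S)$.*

Let $k$ be given by Theorem 2 with parameters $t$ and $\epsilon/2$. A *packet* consists of $kP$ words, and so has $Q=kPB$ bits.

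**Proposition 2.** *For every $V\ge1$ and every permutation of the bits of $V$ packets, there is a modular circuit of size $\tilde O(VQ\,t^{1/4+\epsilon/2})$ with a family of at most $Vt^{O(1)}$ regions such that the following holds. If the input tables represent the packets and all these regions are good, then the output tables represent the permuted packets.*

### B. Assembling the Circuit

We now prove Theorem 1 from these statements.

***Segments.*** Start with a circuit of size at most $s$ for $f$. Insert trees of identity gates so that every node, including every input, has fan-out at most two. There are still $O(s)$ nodes. Order them topologically, with the inputs first. After adding dummy gates, cut the order into $2^D$ segments of $M=Qt^6$ nodes each. Since $M=t^{O(1)}$, we can do this with $2^DM=O(s)$. Note that $DQ\le M$.

***Wires between segments.*** Assign each wire between two different segments to the smallest dyadic interval $\mathcal I$ of segments containing both ends. The wire runs from the left half of $\mathcal I$ to the right half. Let $n_{\mathcal I}$ be the number of wires assigned to $\mathcal I$.

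Each segment in the left half writes the values of its wires assigned to $\mathcal I$ into packets, padding the last with zeros. Each segment in the right half reads its values from packets arranged in the same way. Either side uses at most $n_{\mathcal I}/Q+|\mathcal I|$ packets. Add dummy packets until both sides have the same number $V_{\mathcal I}$. Delivering the values is then a permutation of the bits of $V_{\mathcal I}$ packets. We carry it out by Proposition 2, after the left half and before the right half. The total number of bits permuted is
$$\sum_{\mathcal I}V_{\mathcal I}Q\le\sum_{\mathcal I}n_{\mathcal I}+D2^DQ=O(s).$$

A segment has $O(M)$ incident wires and lies in $D$ dyadic intervals of length at least two. It is therefore a circuit on words of volume $O(M+DQ)=O(M)$. We implement it by Proposition 1 and declare its modules a region. The segment containing the output gate produces one extra word, which holds $f(\mathbf x)$. The modules constructed so far have total size $\tilde O(s\,t^{1/4+\epsilon/2})$.

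***Reading the input.*** Group the input variables into $\lceil n/B\rceil$ words, padding the last with zeros. Each word belongs to one segment, since $B$ divides $M$. For each such word $w$ and each $z\in\mathbb F_q^d$, a separate module computes $\mathrm{Enc}(w)(z)$. This is a linear combination of $B$ input bits with fixed coefficients. The module adds up the bits that share a coefficient and then combines the $q$ sums, using $O(B+q\log q)=O(t)$ gates.

The modules of one word form a region. If it is good, their table represents $w$. All these modules read only input variables, and their total size is $O(nt+t^2)$.

***Error analysis.*** We have specified at most $st^{O(1)}\le s^2$ regions. Each has at most $t^b$ modules, for a constant $b$ depending only on $\epsilon$. If all are good, then by induction along the circuit the last table represents a word holding $f(\mathbf x)$.

Apply Lemma 1 with $\kappa=b+4$. A region fails to be good with probability at most
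$$\binom{t^b}{t}t^{-\kappa t}\le t^{-4t}\le s^{-3},$$
because $t\log t\sim\log s$. Hence all regions are good with probability at least $1-1/s$.

It remains to take the majority of each bundle of the last table, decode the table, and output the relevant bit. As a function of the wires in those bundles, this has a circuit of size $t^{O(1)}$. We compute it by (F1), decreasing $p_0$ if necessary. The noise in this last circuit is independent of its inputs, so the total error probability is at most $1/4+1/s\le1/3$.

***Size analysis.*** By Lemma 1, for an absolute constant $c$ the noisy circuit has size
$$O\big(s\,t^{1/4+\epsilon/2+c/d}\big)+O(nt\log t)+t^{O(1)}.$$
Choose $d\ge2c/\epsilon$. We have $t\le\log s$, $t\log t=O(\log s)$, $t^{O(1)}=O(s)$ and $n\log s\le n\log n+s$. This gives the bound of Theorem 1. ∎

### C. Proof of Propositions

*Proof of Proposition 1.* We prove the following claim by induction on $i=0,\dots,d$, with one absolute constant $c$ for all $i$.

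> Let $q^iPB\le S\le t^{O(1)}$. Every circuit on words of volume at most $S$ has a modular circuit of size $Sq^c(\log t)^{O(1)}$ with the following property. If the input tables represent words and fewer than $t$ modules are faulty, then the output tables represent some words. If also fewer than $q^i$ modules are faulty, these words are correct.

The case $i=d$ gives the proposition, since $q^d>t$ and $q^dPB=O(t^5)$.

For $i=0$, one module decodes the inputs and evaluates the circuit. Its outputs are padded to a multiple of $PB$ bits and passed to importers. The claim follows from Lemmas 2 and 3.

For $i\ge1$, cut the gates in topological order into $q$ *chunks* of at most $\lceil S/q\rceil$ gates. Regard each chunk as a circuit that outputs the values of all its gates. By (F4), one universal circuit $U$ can evaluate any chunk. After padding to whole words, its volume is at most some $S'$ with $S/q\le S'=O((S/q)\log S)$.

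We keep a *state*, stored in words, with a claimed value for every gate. Initially all claimed values are zero. A gate is *inconsistent* if its claimed value differs from the result of applying it to the claimed values of its predecessors, where inputs have their true values. Repeat the following steps $2q$ times.

1. Find the first chunk with an inconsistent gate, or take the first chunk if there is none. Output its program and the claimed values of its inputs.
2. Evaluate $U$ on these data, using the claim for $i-1$.
3. If some chunk has an inconsistent gate, overwrite the claimed values of the first such chunk with the result of step 2. Otherwise keep the state.

Finally, read the outputs from the state and the inputs. Steps 1 and 3 and the final reading have circuits of volume $O(qS')=O(S\log S)$ and depth $O(\log S)$. We implement them by Lemma 4.

Suppose fewer than $t$ modules are faulty. Then steps 1 and 3 are always correct, and step 2 always returns tables that represent words. The chunks before the first inconsistent gate hold their true values and are never overwritten. Whenever step 2 is correct and an inconsistent gate exists, one more chunk joins this initial part. If fewer than $q^i$ modules are faulty, then fewer than $q$ executions of step 2 contain $q^{i-1}$ or more faults. More than $q$ executions are therefore correct, and so is the final state.

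Let $c'$ be the absolute exponent in Lemma 4. The size is at most
$$2q\Big(O(q^{c'}S\log S)+S'q^c(\log t)^{O(1)}\Big).$$
This is $Sq^c(\log t)^{O(1)}$ provided $c\ge c'+1$. Only the exponent of $\log t$ grows with $i$. ∎

*Proof of Proposition 2.* Let $\mathcal X=[V]\times\mathcal H^d$, and index the bits by $\mathcal X\times[kP]$. The packets then form $kP$ registers over $\mathcal X$, each stored in $V$ words. Factor the permutation by (F3). The first and third factors act within each packet. We implement them packet by packet using Lemma 4, in total size $\tilde O(VQ)$, and declare each of these implementations a region.

The second factor applies a permutation of $\mathcal X$ to each register. We run $P$ copies of the network of Theorem 2, each on $k$ registers. The copies have the same instructions and differ only in the permutations assigned to the links.

A local instruction is carried out word by word using Lemma 2. A link is carried out for all $P$ copies together, as follows. Each of the $PV$ source words is decoded by its own module. The resulting bits are wired, according to the $P$ assigned permutations, to $V$ importers. The $v$th importer produces the $v$th word of each of the $P$ output registers. Each instruction thus costs $\tilde O(PVB)$ gates over all copies. Multiplying by the $O(kt^{1/4+\epsilon/2})$ instructions gives the stated size.

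Declare every importer and every implementation from Lemma 2 a region. If these are good, every table represents a word and every local instruction is correct. The represented words then form an execution of each copy of the routing network.

In a given copy, associate with a pair (link, $x$) the module that decodes the bit destined for $x$, together with all modules of the importer that receives this bit. By Lemma 3, the pair fails only if one of its associated modules is faulty. For each copy and each cone, declare the set of modules associated with its pairs a region. This set has $t^{O(1)}$ modules. The pairs of a cone have distinct links, so their sets of modules are disjoint. If the region is good, fewer than $t$ pairs of the cone fail, and the corresponding output bit is correct by Theorem 2. The total number of regions is at most $Vt^{O(1)}$. ∎

### D. Proof of Lemmas

*Proof of Lemma 1.* We use von Neumann's multiplexing in the form given by Pippenger (1985). Let $\Delta=401$. For every $r\ge1$ there are $r$ tuples in $[r]^\Delta$ such that, for every $\mathcal Z\subseteq[r]$ with $|\mathcal Z|\le r/4$, at most $r/32$ tuples have a majority of their entries in $\mathcal Z$. Indeed, a uniformly random tuple has such a majority with probability at most $e^{-\Delta/8}$. So $r$ independent tuples violate the requirement with probability at most $4^re^{-\Delta r/256}<1$.

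Given a circuit, replace each gate by a *stage*. A stage consists of $r$ copies of the gate, followed by $r$ disjoint majority circuits that read the copies according to the tuples. Their outputs form the bundle of the gate. The $i$th copy reads the $i$th wire of each predecessor bundle, and an input of the circuit serves as all $r$ wires of its own bundle. A stage has at most $c_1r$ gates, for an absolute constant $c_1$.

Call a stage *bad* if more than $r/32$ of its gates are flipped. This has probability at most $2^{c_1r}p^{r/32}\le2^{-r}$ when $p\le p_0=2^{-32(c_1+1)}$. Suppose a stage is not bad and each predecessor bundle has at most $r/16$ wrong wires. Then at most $r/8+r/32\le r/4$ copies are wrong, so at most $r/32+r/32=r/16$ outputs are wrong. Hence, if no stage is bad, all bundles have the correct majority, whatever the input of the circuit.

Take $r$ odd. In each module, replace every input that comes from another module by $r$ inputs feeding a majority circuit of size $O(r)$. Apply the transformation above to the enlarged module, and connect these $r$ inputs to the wires of the corresponding bundle. A module of size $S$ now has $O(r^2S)$ gates, or $O(rS)$ gates if it reads only input variables.

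Declare a module faulty if one of its stages is bad. These events depend on disjoint sets of flips, so they are independent. A module that is not faulty maps the majorities of its input bundles correctly to the majorities of its output bundles, even if an input bundle is almost evenly split. Each module is faulty with probability at most $rt^{O(1)}2^{-r}$. This is at most $t^{-\kappa}$ for a suitable $r=O(\log t)$. ∎

*Proof of Lemma 2.* A fixed word is produced by one module for each point of $\mathbb F_q^d$. The other instructions use rounds $0,\dots,d$, each with one module for each point.

Round 0 applies the pointwise operation to the input tables, or copies the table in the case of a shift. With exact codewords as inputs and no faults, this gives the table of a polynomial of degree less than $2h$ in each variable.

In round $i\ge1$, the module at $z$ reads the line through $z$ parallel to axis $i$. It decodes the line to a polynomial $g$ of degree less than $2h=q/2$, correcting up to $q/4$ errors. It then outputs $g^*(z_i)$, where $g^*$ has degree less than $h$ and agrees with $g$ on $\mathcal H$. For a shift along axis $i$, the polynomial $g^*$ takes the shifted values on $\mathcal H$ instead.

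The map $g\mapsto g^*$ is linear and acts on one variable, so it preserves the degree bounds in the other variables. With exact inputs and no faults, round $d$ therefore produces the codeword of the desired result. We count errors against this ideal execution. By (F2), the total size is $\tilde O(B)$.

Let $\mathcal O_0$ be the set of errors after round 0, so that $|\mathcal O_0|\le2E+t\le3E$. Let $\mathcal N_0=\emptyset$. For a set $\mathcal A\subseteq\mathbb F_q^d$, let $\Gamma_i(\mathcal A)$ be the union of the lines parallel to axis $i$ that contain at least $q/8$ points of $\mathcal A$. Then $|\Gamma_i(\mathcal A)|\le8|\mathcal A|$. Define
$$\mathcal O_i=\Gamma_i(\mathcal O_{i-1}),\qquad\mathcal N_i=\Gamma_i(\mathcal N_{i-1})\cup\mathcal F_i,$$
where $\mathcal F_i$ is the set of points whose module in round $i$ is faulty. By induction, the errors after round $i$ lie in $\mathcal O_i\cup\mathcal N_i$: at any other point, a nonfaulty module reads a line with fewer than $q/4$ errors.

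Also by induction, membership in $\mathcal O_i$ does not depend on the first $i$ coordinates. So $\mathcal O_d$ is either empty or all of $\mathbb F_q^d$. By (4), $|\mathcal O_d|\le8^d\cdot3E<q^d$, so it is empty. Finally, $|\mathcal N_i|\le8|\mathcal N_{i-1}|+t$ gives $|\mathcal N_d|\le8^dt=E$, as required.

Without faults, rounds $1,\dots,d$ with no shift turn any table representing $w$ into $\mathrm{Enc}(w)$, whose restriction to $\mathcal H^d$ is $w$. This gives the decoder. The encoder extends $w$ along one axis at a time. ∎

*Proof of Lemma 3.* Let $R=\lceil12t\log P\rceil$. We first find a binary $R\times P$ matrix $\Phi$ with at most $RP/t=O(P\log t)$ ones, in which any $t$ columns are linearly independent over $\mathbb F_2$. Let each entry be one independently with probability $1/(2t)$. For a fixed set of $u$ columns, $1\le u\le t$, a row contains exactly one 1 in those columns with probability at least $u/(4t)$. The columns therefore sum to zero with probability at most $P^{-3u}$. Since $\sum_{u\ge1}P^uP^{-3u}<1/2$, independence holds with probability greater than $1/2$. By Markov's inequality, the bound on the number of ones holds with probability at least $1/2$. So $\Phi$ exists.

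The importer has four steps.

1. For each $i\in[P]$, one module encodes the $i$th group of $B$ bits into a table $Y_i$.
2. For each $z\in\mathbb F_q^d$, one module computes $Z_\rho(z)=\sum_i\Phi_{\rho i}Y_i(z)$ for all $\rho\in[R]$.
3. For each $z$, one module reads the whole of $Z_1,\dots,Z_R$ and tests whether they all lie in $\mathcal C$. It outputs $(Y_1(z),\dots,Y_P(z))$ if they do, and zeros otherwise.
4. Using $q-2$ multiplications from Lemma 2, the function represented by each of the $P$ tables is raised pointwise to the power $q-1$.

Membership in $\mathcal C$ is tested by encoding the restriction to $\mathcal H^d$ and comparing. The total size is $\tilde O(PB+RB^2)=\tilde O(PB)$. If there are no faults, the test passes and the outputs are correct.

Suppose fewer than $t$ modules are faulty. All nonfaulty modules in step 3 read the same tables and reach the same verdict. If they reject, each table after step 3 is within distance $t$ of zero.

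Suppose they accept, and let $\mathcal J$ be the set of $i$ whose module in step 1 is faulty. For $i\notin\mathcal J$, the table $Y_i$ is a codeword. For $i\in\mathcal J$, the independence of the columns in $\mathcal J$ gives $\lambda\in\mathbb F_2^R$ such that $\lambda\Phi$ is one at $i$ and zero on the rest of $\mathcal J$. At every $z$ whose module in step 2 is not faulty,
$$Y_i(z)=\sum_\rho\lambda_\rho Z_\rho(z)-\sum_{i'\notin\mathcal J}(\lambda\Phi)_{i'}Y_{i'}(z).$$
The right side, as a function of $z$, is a codeword. So each table after step 3 agrees with a codeword except at points with a faulty module in step 2 or 3.

With either verdict, each table after step 3 is within distance $t\le E$ of $\mathcal C$. Step 4 then yields tables that represent words, because $a^{q-1}\in\{0,1\}$ for all $a\in\mathbb F_q$. ∎

*Proof of Lemma 4.* First consider an array of bits indexed by $\mathcal H^e$, where $d\le e=O(1)$, stored in $h^{e-d}$ words. By repeated use of (F3), any permutation of $\mathcal H^e$ is a product of $2e-1$ permutations that each change only one coordinate. To apply one of these, form the $h$ cyclic shifts of the array along that axis, take the AND of each with a fixed mask, and take the OR of the results. A shift along one of the first $d$ axes is an instruction of Lemma 2, and a shift along another axis only renames words. Thus any permutation of the array can be implemented in size $\tilde O(h^e)$.

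Now modify the given circuit so that its outputs are distinct gates and all fan-outs are at most two. The result has $O(S)$ nodes and depth $O(\log^2t)$. Keep one bit per node in an array with $h^e=O(hS)$ cells, initialized with the input words followed by zeros.

In one parallel step, every gate recomputes its bit from the bits of its predecessors. To carry out such a step, classify each wire by which outgoing wire of its source it is, and which operand of its target it is. Each of the four classes is a partial injection between cells, and so extends to a permutation. Four permutations and fixed masks therefore produce the arrays of first and second operands. A constant number of bitwise operations with fixed masks then applies the right gate in each cell and leaves the inputs unchanged.

After $O(\log^2t)$ steps, every cell holds its true value. One more permutation arranges the outputs into words. The total size is $\tilde O(S)$. ∎

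## Appendix B: Detailed Proof of Theorem 2

### A. The Recursive Network

Let $W\ge3$ be an integer depending only on $\epsilon$, and put $T=W^2$. Let $\beta\ge2$ be the least power of two for which $K=\beta^W$ satisfies $(K/4)^T\ge t$. Then
$$K^T=\Theta(t). \tag{5}$$
For integers $0\le r\le T$ and $0\le\mu\le W^2$, define
$$m(r,\mu)=2^{T-r}K\beta^\mu,\qquad\varphi(\mu)=\frac{\mu^2}{2W^2},\qquad\gamma=\frac W4+\frac32.$$
Every length $m(r,\mu)$ is a multiple of $K$ and is at most $2^TK^{W+1}$. By (F2), there is a number $G=O(K^{W+c_0})$, with $c_0$ absolute, that bounds two quantities for every message of such a length: its number of registers, and the number of local instructions needed to encode it, decode it and produce a zero register for padding.

We say that an output message is *wrong at $x$* if it differs at $x$ from the result of permuting the corresponding input message, as actually supplied to the network.

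**Proposition 3.** *For all $r$ and $\mu$ as above, there is a routing network $\mathsf N(r,\mu)$ for $K^{2r}$ messages of length $m(r,\mu)$ that uses at most*
$$G\,4^r\beta^{\gamma r+\varphi(\mu)}$$
*instructions per message. Given one permutation for each message, one can assign permutations to the links and choose a cone for each output message and position $x$ so that:*

1. *the cone has at most $GK^{2r}$ pairs, no two of which have the same link;*
2. *if the output is wrong at $x$, then at least $(K/4)^r$ pairs of the cone fail.*

To deduce Theorem 2, take $\mathsf N(T,0)$ and pad each input register with zeros to a message. By (5), we have $k=K^{2T}=O(t^2)$. An error requires at least $(K/4)^T\ge t$ failing pairs. Since $\beta^{\gamma T}=(K^T)^{1/4+3/(2W)}$ and $G=O(t^{(W+c_0)/W^2})$, the number of instructions per input is
$$O\Big(t^{\frac14+\frac3{2W}+\frac{W+c_0}{W^2}}\Big).$$
For large $W$ this is $O(t^{1/4+\epsilon})$, and the cones have size $GK^{2T}=O(t^3)$. This proves Theorem 2. ∎

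### B. Proof of the Proposition

The choice of $j$ in each gadget rests on the following lemma.

**Lemma 5.** *Let $0\le\mu\le W^2$ be an integer. Put $z=\lfloor\mu/W\rfloor$, $\mu^+=\mu+W-z$ and $\mu^-=\mu-z$. Then $0\le\mu^-\le\mu^+\le W^2$, and*
$$\varphi(\mu^+)\le\varphi(\mu)+\gamma,\qquad z+\varphi(\mu^-)\le\varphi(\mu)+\gamma.$$

*Proof of Proposition 3.* We use induction on $r$. For $r=0$, send each register of the single message through its own link. The cone at $x$ consists of these links, each paired with $x$.

***Construction.*** Let $r\ge1$. Take $z$ and $\mu^\pm$ from Lemma 5, and put $j=\beta^{W-z}$, so that $K/j=\beta^z$. Distribute the $K^{2r}$ messages among copies of Algorithm 1 with parameters $K$ and $j$. This takes $\beta^zK^{2(r-1)}$ copies, which we divide into $\beta^z$ groups of $K^{2(r-1)}$ copies. With $m=m(r,\mu)$, the relays and chords in (3) have lengths
$$2mj=m(r-1,\mu^+)\qquad\text{and}\qquad2mj/K=m(r-1,\mu^-).$$

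Every transmission in a gadget has a name: the first relay at a point, the second relay at a point, or the chord of a line. For each group and each name, collect the $K^{2(r-1)}$ transmissions with that name and pass them through a separate subnetwork. Use $\mathsf N(r-1,\mu^+)$ for relays and $\mathsf N(r-1,\mu^-)$ for chords. All gadgets perform their transmissions in the same order, so the result is a straight-line program. Its instructions do not depend on the permutations.

***Error analysis.*** Fix an output message, at a point $(i,a)$ of some gadget, and a position $x$. Each of its $K$ shares passes through $j$ transmissions on its line: the first relays with indices $i+1,\dots,j$, then the chord, then the second relays with indices $1,\dots,i-1$. By (2), their permutations compose to $\pi_{i,a}$.

Tracing back from $x$ determines one output position of each of these transmissions. If none of them is wrong at that position, the share arrives correctly at $x$. Let the cone be the union, over all $K$ shares, of the cones of these transmissions at these positions.

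No share uses a relay at $(i,a)$. Two lines through $(i,a)$ have no other common point, and they have different chords. The $Kj$ transmissions therefore have distinct names and lie in distinct subnetworks. Hence the links in the cone are distinct, and the cone has at most $Kj\cdot GK^{2(r-1)}\le GK^{2r}$ pairs.

Encoding and decoding act position by position, so they commute with permutations. If the output is wrong at $x$, then more than $K/4$ shares are wrong at $x$. Each of these has a wrong transmission, whose cone contains at least $(K/4)^{r-1}$ failing pairs by induction. These cones are disjoint, so at least $(K/4)^r$ pairs fail.

***Size analysis.*** Let $A(r,\mu)$ be the number of instructions per message. By (3), the induction hypothesis and Lemma 5,
$$
\begin{aligned}
A(r,\mu)&\le G+2A(r-1,\mu^+)+\beta^zA(r-1,\mu^-)\\
&\le G+G\,4^{r-1}\beta^{\gamma(r-1)}\big(2\beta^{\varphi(\mu^+)}+\beta^{z+\varphi(\mu^-)}\big)\\
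&\le G+3G\,4^{r-1}\beta^{\gamma r+\varphi(\mu)}\\
&\le G\,4^r\beta^{\gamma r+\varphi(\mu)}.
\end{aligned}
$$
This completes the induction. ∎

### C. Proof of the Lemma

*Proof of Lemma 5.* The function $\mu-\lfloor\mu/W\rfloor$ is nondecreasing on the integers. It equals $0$ at $\mu=0$ and $W^2-W$ at $\mu=W^2$. Since $\mu^+=\mu^-+W$, the bounds on $\mu^\pm$ follow.

We have $0\le z\le W$, $zW\le\mu<(z+1)W$ and $z(W-z)\le W^2/4$. Therefore
$$\varphi(\mu^+)-\varphi(\mu)=\frac{\mu(W-z)}{W^2}+\frac{(W-z)^2}{2W^2}\le\frac{(z+1)(W-z)}W+\frac12\le\frac W4+\frac32$$
and
$$z+\varphi(\mu^-)-\varphi(\mu)=z-\frac{\mu z}{W^2}+\frac{z^2}{2W^2}\le\frac{z(W-z)}W+\frac12\le\frac W4+\frac12.$$
Both quantities are at most $\gamma$. ∎
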